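\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{claim}{section}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pt}{\partial_t}
\newcommand{\pr}{\partial_r}

\begin{document}

\title{Soliton resolution and inelastic collisions\\ for equivariant wave maps with rotating bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study wave maps $\Phi:\RR^{1+2}\to\Sp\subset\CC\times\RR$ of the form
$$\Phi(t,re^{i\theta})=\big(e^{ik\theta}v(t,r),z(t,r)\big),\qquad k\geq1,$$
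where $v$ is complex valued. In this full equivariant class each soliton has a phase as well as a scale. We prove that every finite energy solution splits, for all times close to its final time, into a fixed number of rescaled and rotated solitons, a radiation term, and an error which tends to zero in the energy norm.

We also prove that collisions are inelastic: a nonstationary solution which starts as a pure $N$-bubble ends with at most $N-1$ bubbles, and with at most $N-2$ if it is global. The soliton resolution and the absence of elastic collisions were previously known for real $v$, when the system reduces to a scalar equation.

The proofs rest on a rigidity theorem. In the absence of radiation, the tail of the solution forces the largest soliton to follow a polynomial law, while a virial functional forces its scale to be convex in time. No modulation analysis of the other solitons is needed.
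\end{abstract}

\section{Introduction}

We consider wave maps from $\RR^{1+2}$ to $\Sp=\{(v,z)\in\CC\times\RR:\ |v|^2+z^2=1\}$,
\begin{equation}\label{WM}
\pt^2\Phi-\Delta\Phi=\big(|\nabla_x\Phi|^2-|\pt\Phi|^2\big)\Phi .
\end{equation}
Fix an integer $k\geq1$. For a \emph{$k$-equivariant} map $\Phi(t,re^{i\theta})=(e^{ik\theta}v(t,r),z(t,r))$, the profile $u=(v,z)$ solves
\begin{equation}\label{eq}
\pt^2u-\pr^2u-\frac1r\pr u+\frac{k^2}{r^2}(v,0)=\frac q{r^2}\,u,\qquad
q=r^2\big(|\pr u|^2-|\pt u|^2\big)+k^2|v|^2 .
\end{equation}
Its energy is
$$E=\int_0^\infty e\,r\,dr,\qquad e=\frac12\Big(|\pt u|^2+|\pr u|^2+\frac{k^2|v|^2}{r^2}\Big).$$
The stationary solutions of finite energy are
\begin{equation}\label{Q}
Q^\iota_\zeta(r)=\Big(\frac{2\zeta r^k}{r^{2k}+|\zeta|^2},\ \iota\,\frac{r^{2k}-|\zeta|^2}{r^{2k}+|\zeta|^2}\Big),\qquad \iota=\pm1,\quad \zeta\in\CC .
\end{equation}
For $\zeta=0$ these are the poles $\pm\ee$, where $\ee=(0,1)$. For $\zeta\neq0$ we call $Q^\iota_\zeta$ a \emph{soliton}, or a \emph{bubble}. It has scale $|\zeta|^{1/k}$, phase $\arg\zeta$ and energy $2k$.

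\subsection{Review of the collision problem for equivariant wave maps}

There are two basic questions about the large solutions of \eqref{eq}. Does every solution eventually split into solitons and radiation? Can solitons collide without producing radiation?

\medskip

First, both questions are settled in the \emph{scalar class}, where $v$ is real. There $u=(\sin\psi,\cos\psi)$, and \eqref{eq} is a single equation for $\psi$. A decomposition along a sequence of times was obtained by C\^ote \cite{Co} and by Jia and Kenig \cite{JK}. Jendrej \cite{Je} constructed solutions which are pure two-bubbles in one time direction, and Jendrej and Lawrie \cite{JL1} proved that they scatter in the other one. The decomposition for all times is due to Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$, and to Jendrej and Lawrie \cite{JL2} for every $k$. The last two works also exclude elastic collisions in the scalar class. They were preceded by the work of Duyckaerts, Kenig and Merle \cite{DKM1,DKM3} on the radial critical wave equation in odd dimensions.

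\medskip

Second, much less is known outside the scalar class. For general solutions of \eqref{WM}, the results of Sterbenz and Tataru \cite{ST} and Grinis \cite{Gr} describe the solution inside a light cone along a well chosen sequence of times. A description for all times was obtained by Duyckaerts, Jia, Kenig and Merle \cite{DJKM} for blow-up solutions whose energy is slightly above that of one soliton.

The system \eqref{eq} lies between these two settings. It is the usual symmetry class for Schr\"odinger maps, where the rotation of the soliton is an essential part of the dynamics (see e.g.\ \cite{GNT}). To our knowledge, both questions above were open for \eqref{eq} at large energy. The method of \cite{JL2} uses modulation equations in which neighbouring bubbles of scales $\lambda_j\ll\lambda_{j+1}$ interact through a term of exact size $(\lambda_j/\lambda_{j+1})^k$. When the phases are free, this term is formally multiplied by the cosine of the relative phase, so it can vanish and change sign.

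\medskip

Finally, we recall the argument from which this paper starts. Martel and Merle \cite{MM} proved that two nearly equal solitons of the quartic gKdV equation do not collide elastically. They observed that a solution which is pure at both ends of time has better spatial decay than the energy space provides. This decay gives a meaning to a functional which is not defined on the energy space. The functional yields a sharper law for the soliton parameters, and this law, which carries the trace of the tail created by the interaction, contradicts purity. Tails also drive their proof of inelasticity for the five dimensional critical wave equation \cite{MM2}.

\subsection{Main results}

For $f_0,f_1:(0,\infty)\to\CC\times\RR$, let $f_0^h$ be the $\CC$-component of $f_0$, and set
$$\|(f_0,f_1)\|^2=\int_0^\infty\Big(|f_1|^2+|\pr f_0|^2+\frac{k^2|f_0^h|^2}{r^2}\Big)r\,dr .$$
A subscript indicates that the integral is restricted to a set of radii. A \emph{weak solution} on an interval $I$ is a continuous map $u:I\times(0,\infty)\to\Sp$ of class $H^1_{\loc}$, with energy bounded in time, which satisfies \eqref{eq} in the sense of distributions in $r>0$. A \emph{solution} is a weak solution of constant energy such that $t\mapsto(u,\pt u)$ is continuous for $\|\cdot\|$. Smooth equivariant wave maps of finite energy are solutions, and so are their limits in this topology.

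\begin{theorem}[Soliton resolution]\label{T1}
Let $k\geq1$ and let $u$ be a solution of \eqref{eq} on $[0,T_+)$. Set $\Lambda(t)=t$ if $T_+=\infty$, and $\Lambda(t)=T_+-t$ if $T_+<\infty$. There exist an integer $N\geq0$, alternating signs $\iota_1,\dots,\iota_N$, continuous functions $\zeta_j(t)\in\CC\setminus\{0\}$ and a radiation term $(u_0^*,u_1^*)$ such that
\begin{equation}\label{res}
\lim_{t\to T_+}\Big\|\Big(u(t)-u_0^*(t)-\sum_{j=1}^N\big(Q^{\iota_j}_{\zeta_j(t)}-\iota_j\ee\big),\ \pt u(t)-u_1^*(t)\Big)\Big\|=0,
\end{equation}
and $|\zeta_1(t)|\ll\dots\ll|\zeta_N(t)|\ll\Lambda(t)^k$ as $t\to T_+$. The radiation term is as follows.
\begin{enumerate}
\item[\rm (i)] If $T_+=\infty$, then $u_0^*=\pm\ee+(v_L,0)$ and $u_1^*=(\pt v_L,0)$, where $v_L$ is a complex valued finite energy solution of
\begin{equation}\label{free}
\pt^2v_L-\pr^2v_L-\frac1r\pr v_L+\frac{k^2}{r^2}v_L=0 .
\end{equation}
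\item[\rm (ii)] If $T_+<\infty$, then $(u_0^*,u_1^*)$ is a fixed pair of finite energy data for \eqref{eq}.
\end{enumerate}
Moreover $E=2kN+E^*$, where $E^*=\frac12\|(u_0^*,u_1^*)\|^2$.
\end{theorem}

We say that $u$ is a \emph{pure $N$-bubble at $T_+$} if $E^*=0$. By time reversal, the same notions apply at the lower end of the interval of definition.

\begin{theorem}[Inelasticity of all collisions]\label{T2}
Let $k\geq1$ and let $u$ be a nonstationary solution of \eqref{eq} on $(T_-,T_+)$ which is a pure $N_-$-bubble at $T_-$. Then $u$ is not pure at $T_+$. More precisely, its number of bubbles $N_+$ and the energy $E^*$ of its radiation at $T_+$ satisfy
$$N_+\leq N_--1,\qquad E^*=2k(N_--N_+).$$
If $T_+=\infty$, then $N_+\leq N_--2$.
\end{theorem}

Both results follow from the next statement. Here and below $\nabla=(\pt,\pr)$ and $\Pi=\RR\times(0,\infty)$.

\begin{theorem}[Rigidity]\label{T3}
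Let $u$ be a weak solution of \eqref{eq} on $\RR$ such that $r|\nabla u|\in L^\infty(\Pi)$. Then $u=Q^\iota_\zeta$ for some $\iota=\pm1$ and $\zeta\in\CC$.
\end{theorem}

\noindent\emph{Comments on the results:}

\medskip

1. For real $v$, Theorems \ref{T1} and \ref{T2} are contained in, or follow from, \cite{DKMM} and \cite{JL2}. What is new is the case of complex $v$, for every $k$, every energy and any number of bubbles. Our proofs do not use those works. The only outside result we need is the existence of a free wave with a given radiation field (Claim \ref{A3}).

\medskip

2. The defect in Theorem \ref{T2} is quantized: a collision converts the energy of at least one whole soliton into radiation. This contrasts with the small defect found in \cite{MM}.

\medskip

3. The bound in Theorem \ref{T3} expresses the absence of radiation, since a free wave of nonzero energy has derivatives of size $r^{-1/2}$ near the light cone. Nothing is required at $r=0$ beyond bounded energy. This is why the theorem applies to weak limits.

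\medskip

4. We make no claim about which functions $\zeta_j(t)$ occur, or about the convergence of their phases. The proof uses the symmetry in an essential way, and the problem without symmetry remains open.

\subsection{Strategy of the proofs}

(1) We first describe the tail of a solution $u$ as in Theorem \ref{T3}. Since $u$ does not radiate, it can be integrated inwards from $r=\infty$, with $r$ as the evolution variable. This device is classical for one dimensional waves (see e.g.\ \cite{Zu}). For \eqref{free} it gives a positive kernel, hence sharp pointwise bounds. We find that on large time scales
$$v(t,r)\approx p(t)\,r^{-k},\qquad p\ \text{a complex polynomial},\quad \deg p\leq k-1 .$$
Such polynomial tails are familiar from the theory of nonradiative waves \cite{KLLS,DKM3,CDKM}. The degree $k$ is a resonant case. We exclude it with a functional obtained by pairing $v$ with a self-similar solution of \eqref{free}.

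\medskip

(2) By \eqref{Q}, the largest bubble then has scale $\ell(t)\approx|p(t)/2|^{1/k}$. We now follow the idea of \cite{MM} recalled above. The functional $\int \pt u\cdot r\pr u\;r\,dr$ is not defined on the energy space, but the decay obtained in (1) allows us to use it with a negligible truncation error. It gives the law $\ell''\geq0$. Whatever happens at smaller scales enters only through its kinetic energy, which has a favourable sign. The two laws are incompatible unless $p$ is constant, and in that case the same functional shows that $\pt u=0$.

A comparison between the tail and the largest scale also appears in \cite{DKM3}. There it is combined with a modulation analysis of all the solitons, which is not needed here.

\medskip

(3) Finally, we deduce the resolution from the rigidity, as in the general scheme of \cite{DKM1,DKM3}. Estimates along light rays, in the spirit of Christodoulou and Tahvildar-Zadeh \cite{CT}, show that every limit of rescalings of a solution near $T_+$ satisfies the assumption of Theorem \ref{T3}. Hence the number of bubbles is eventually constant. A multiplier of the type used in \cite{JK} shows that no energy is left between the bubbles.

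\medskip

Step (1) is carried out in Section 2 and step (2) in Section 3. Theorem \ref{T1} is proved in Section 4 and Theorem \ref{T2} in Section 5. Appendix A collects the identities satisfied by weak solutions and two standard facts.

\section{The tail of a nonradiative solution}

Set
$$\LL v=r^2(\pt^2v-\pr^2v)-r\pr v+k^2v,\qquad \Omega_R=\{(t,r):\ r\geq R,\ |t|\leq2r\}.$$
The first component of \eqref{eq} reads $\LL v=qv$. For a complex polynomial $p$ with $\deg p\leq k$, define
\begin{equation}\label{Vp}
V_p(t,r)=\sum_{0\leq 2i\leq k}a_i\,p^{(2i)}(t)\,r^{2i-k},\qquad a_0=1,\quad a_i=\frac{a_{i-1}}{4i(i-k)} .
\end{equation}
Then $\LL V_p=0$. Note that $V_{t^m}$ is the product of $r^{m-k}$ and a polynomial of degree $m$ in $t/r$.

In Sections 2 and 3, $u=(v,z)$ denotes a nonconstant weak solution satisfying the assumption of Theorem \ref{T3}. In particular $q$ is bounded. Constants may depend on $u$. We set
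$$\mu(R)=\sup_{\Omega_R}|v|,\qquad \lambda(R)=R\,\mu(R)^{1/k}.$$

\begin{proposition}[Structure of the tail]\label{P21}
The following hold.
\begin{enumerate}
\item[\rm (i)] Decay. We have $\mu(R)>0$ and $\mu(R)\to0$ as $R\to\infty$. On $\Omega_R$, $r|\nabla u|\leq C\mu(R)$. For every $K\geq1$,
\begin{equation}\label{decay}
|v|+r|\nabla u|\leq C_K\min\Big(1,\Big(\frac{\lambda(R)}r\Big)^k\Big)\quad\text{for } |t|\leq KR,\ 0<r\leq KR .
\end{equation}
\item[\rm (ii)] Outer limit. Every sequence $R_n\to\infty$ has a subsequence along which
\begin{equation}\label{outer}
\frac{v(R_n\,\cdot,R_n\,\cdot)}{\mu(R_n)}\to V_p\quad\text{in }W^{1,\infty}_{\loc}(\Pi),
\end{equation}
for some polynomial $p$ with $\deg p\leq k-1$ (possibly $p=0$).
\item[\rm (iii)] Matching. Along such a subsequence, for $|\tau|\leq K$ and $\rho>0$,
\begin{equation}\label{match}
\limsup_{n\to\infty}\big|\rho^k\,v(R_n\tau,\lambda(R_n)\rho)-p(\tau)\big|\leq C_K\rho^{-2k}.
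\end{equation}
\end{enumerate}
\end{proposition}

The rest of this section proves Proposition \ref{P21}.

\subsection{Preliminary linear estimates}

In this subsection only, $v$ denotes an arbitrary locally Lipschitz function from $\Pi$ to $\CC$.

\begin{lemma}[Integration from infinity]\label{L21}
Assume $\LL v=f\in L^\infty_{\loc}(\Pi)$. Set $w=r^{1/2}v$ and $F=r^{-3/2}\big((k^2-\frac14)v-f\big)$, so that $\pr^2w-\pt^2w=F$.
\begin{enumerate}
\item[\rm (i)] If $|v|+r|\nabla v|+|f|$ is bounded on $\Omega_1$, then almost everywhere in $\Pi$,
\begin{equation}\label{int}
(\pr\pm\pt)w(t,r)=-\int_0^\infty F(t\mp s,r+s)\,ds .
\end{equation}
If in addition $|f|\leq C_0|v|$, then
\begin{equation}\label{grad}
r|\nabla v(t,r)|\leq C\sup\big\{|v(t',r')|:\ |t'-t|\leq r'-r\big\}.
\end{equation}
\item[\rm (ii)] Let $B_R=\Omega_R\cap\{r\leq2R\}$ and $\bar f(s)=\operatorname{ess\,sup}_{|t|\leq R+s}|f(t,s)|$. For $0<r\leq R$,
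\begin{equation}\label{inward}
r^k\sup_{|t|\leq R+r}|v(t,r)|\leq CR^k\big\||v|+R|\nabla v|\big\|_{L^\infty(B_R)}+\frac1{2k}\int_r^Rs^{k-1}\bar f(s)\,ds .
\end{equation}
\item[\rm (iii)] If $|v|+r|\nabla v|$ is bounded on $\Pi$, $|f|\leq C_0|v|$, and $v=0$ for $r\geq|t|$, then $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proof of (i). Along almost every ray $s\mapsto(t\mp s,r+s)$, the function $(\pr\pm\pt)w$ is locally Lipschitz with derivative $F$. The ray eventually enters $\Omega_1$, where $|\nabla w|\leq Cr^{-1/2}$. This gives \eqref{int}, and \eqref{grad} follows.

\medskip

Proof of (ii). Let $M$ be the $L^\infty$ norm in \eqref{inward}, and let $W(r)=\sup_{|t|\leq R+r}|w(t,r)|$. We use d'Alembert's formula with Cauchy data on $\{r=R,\ |t|\leq2R\}$. The triangle of dependence of a point with $|t|\leq R+r$ is contained in $\{|t'|\leq R+r'\}$. Therefore
$$W(r)\leq CMR^{1/2}+\int_r^R(s-r)\Big(\frac{k^2-\frac14}{s^2}W(s)+s^{-3/2}\bar f(s)\Big)ds .$$
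The kernel is nonnegative, so $W$ is bounded by the solution $r^{1/2}y(r)$ of the corresponding equality. This function satisfies
$$(r\pr)^2y-k^2y=\bar f,\qquad y(R)=CM,\qquad Ry'(R)=-\tfrac12CM .$$
Hence
$$y(r)\leq CM\Big(\frac Rr\Big)^k+\frac1{2k}\int_r^R\Big[\Big(\frac sr\Big)^k-\Big(\frac rs\Big)^k\Big]\bar f(s)\frac{ds}s,$$
which proves \eqref{inward}.

\medskip

Proof of (iii). Let $R>0$ and $\Sigma=\{r\geq R,\ 0\leq t-r\leq\epsilon R\}$. Since $w=0$ on $\{t=r\}$ and $|\nabla w|\leq Cr^{-1/2}$, the number $M=\sup_\Sigma|w|$ is finite. By \eqref{int} and $|F|\leq Cr^{-2}|w|$, we have $|(\pr-\pt)w|\leq CM/R$ on $\Sigma$. Integrating along the segments $s\mapsto(t-s,r+s)$ up to the line $t=r$, we get $M\leq C\epsilon M$. So $M=0$ for some $\epsilon>0$ independent of $R$.

The same argument applies for $t<0$. Thus $v=0$ on $\{r\geq R,\ |t|\leq r+\epsilon R\}$. By d'Alembert's formula and Gronwall's lemma, the restriction $r\geq R$ can be removed. Now let $R\to\infty$.
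\end{proof}

\begin{lemma}[Linear Liouville property]\label{L22}
If $\LL v=0$ and $|v|+r|\nabla v|$ is bounded on $\Omega_1$, then $v=V_p$ for some $p$ with $\deg p\leq k$.
\end{lemma}

\begin{proof}
Here $F=(k^2-\frac14)r^{-2}w$, so the right-hand side of \eqref{int} is locally Lipschitz and can be differentiated in $t$. Hence $\pt v$ satisfies the assumptions of the lemma. By induction and \eqref{grad},
$$|\pt^jv|+r|\nabla\pt^jv|\leq C_jr^{-j}\quad\text{on }\Omega_1,\qquad j\geq0 .$$
Apply \eqref{inward} to $\pt^{k+1}v$ and let $R\to\infty$. We find $\pt^{k+1}v=0$.

Thus $v=\sum_{j\leq m}t^jg_j(r)$ with $m\leq k$. The top coefficient solves $(r\pr)^2g_m=k^2g_m$ and is bounded at infinity, so $g_m=cr^{-k}$. Subtracting $cV_{t^m}$, which satisfies the same assumptions, we conclude by induction on $m$.
\end{proof}

Let $\mathrm T_k$ be the Chebyshev polynomial, $\mathrm T_k(\cos\theta)=\cos k\theta$. The function $\Theta=\mathrm T_k(t/r)$ solves $\LL\Theta=0$ (see \eqref{ss} below). By Lemma \ref{L22} and homogeneity, it is a nonzero multiple of $V_{t^k}$.

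\subsection{Decay estimates}

We return to the solution $u$ and prove Proposition \ref{P21} (i).

\medskip

\emph{Step 1. $\mu(R)\to0$.} Otherwise there are points $(t_n,r_n)$ with $r_n\to\infty$, $|t_n|\leq2r_n$ and $|v(t_n,r_n)|\geq\eta>0$. A subsequence of $v(r_n\cdot,r_n\cdot)$ converges locally uniformly to some $\tilde v\neq0$. This limit satisfies $|\tilde v|+r|\nabla\tilde v|\leq C$ and $|\LL\tilde v|\leq C|\tilde v|$.

By Claim \ref{A1} (iii)--(iv), $|v(t,r)|^2$ is bounded for $r>|t|$ by a multiple of the energy of $u$ at time $0$ in $(r-|t|,\infty)$. Hence $\tilde v=0$ for $r\geq|t|$. This contradicts Lemma \ref{L21} (iii).

\medskip

\emph{Step 2. Inward growth.} At points where $|v|\leq\frac12$ we have $|\nabla u|\leq2|\nabla v|$, and elsewhere $r|\nabla u|\leq C\leq2C|v|$. So \eqref{grad} holds with $\nabla u$ in place of $\nabla v$. In particular $r|\nabla u|\leq C\mu(R)$ on $\Omega_R$.

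Fix $R$, write $\lambda=\lambda(R)$, and for $0<r\leq R$ set
$$m(r)=\sup\big\{|v(t',r')|:\ r'\geq r,\ |t'|\leq R+r'\big\}.$$
This function is continuous, and $m(R)\leq\mu(R)$. For $|t|\leq R+r$ we have $r|\nabla u|\leq Cm(r)$, and so $|qv|\leq Cm(r)^3$. Therefore \eqref{inward} gives
\begin{equation}\label{boot}
r^km(r)\leq C_1\lambda^k+C_1\int_r^Rs^{k-1}m(s)^3ds,\qquad 0<r\leq R .
\end{equation}
If $\mu(R)=0$, then $m=0$ by Gronwall's lemma. The same is then true for all larger $R$, so $u$ is constant, which we have excluded. Hence $\mu(R)>0$.

As long as $s^km(s)\leq2C_1\lambda^k$ on $[r,R]$, the last term in \eqref{boot} is at most $C\lambda^k(\lambda/r)^{2k}$. By continuity, $r^km(r)\leq2C_1\lambda^k$ for $C_2\lambda\leq r\leq R$, where $C_2$ is a large constant. Since $m\leq1$, we obtain $m(r)\leq C\min(1,(\lambda/r)^k)$ on $(0,R]$. This is \eqref{decay} for $K=1$. For general $K$, replace $R$ by $KR$ and use $\lambda(KR)\leq K\lambda(R)$.

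\subsection{The outer limit}

Let $v_n=v(R_n\cdot,R_n\cdot)/\mu(R_n)$. By part (i), the sequence $(v_n)$ is bounded in $W^{1,\infty}_{\loc}(\Pi)$, and $|v_n|+r|\nabla v_n|\leq C$ on $\Omega_1$. Moreover $\LL v_n=O(\mu(R_n)^2)$, uniformly on $\Omega_1$ and on compact sets.

A subsequence therefore converges locally uniformly to a function satisfying the assumptions of Lemma \ref{L22}, that is, to some $V_p$ with $\deg p\leq k$. Formula \eqref{int} applied to $v_n-V_p$ shows that the gradients also converge locally uniformly. This proves \eqref{outer}, except for the bound on the degree.

\subsection{Exclusion of the resonant degree}

In the variables $s=\log r$ and $y=t/r=\cos\theta$, a function $g(s,y)=v(t,r)$ satisfies
\begin{equation}\label{ss}
\LL v=-\partial_s\big(\partial_sg-2y\partial_yg\big)+\partial_\theta^2g+k^2g\qquad\text{for }|t|\leq r .
\end{equation}
We have $2y\partial_yg-\partial_sg=t\pt v-r\pr v$. This leads us to define
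$$b(r)=\frac1{k\pi}\int_0^\pi(t\pt v-r\pr v)(r\cos\theta,r)\cos k\theta\,d\theta .$$

\begin{claim}\label{C21}
The function $b$ agrees almost everywhere with a locally Lipschitz function, which satisfies $|b(r)|\leq C\mu(r)$ and
\begin{equation}\label{bprime}
rb'(r)=\frac1{k\pi}\int_0^\pi(qv)(r\cos\theta,r)\cos k\theta\,d\theta .
\end{equation}
The same functional, evaluated on $V_p=\beta\Theta+\sum_{m<k}c_mV_{t^m}$, is identically equal to $\beta$.
\end{claim}

\begin{proof}
For a smooth function, multiply \eqref{ss} by $\cos k\theta$ and integrate over $(0,\pi)$. The last two terms cancel, since $\partial_\theta g$ and $\sin k\theta$ vanish at both ends. This gives \eqref{bprime} with $\LL v$ in place of $qv$. The Lipschitz case follows by mollification. The bound on $b$ comes from Proposition \ref{P21} (i).

Polynomials in $\cos\theta$ of degree less than $k$ are orthogonal to $\cos k\theta$, so the $V_{t^m}$ with $m<k$ contribute $0$. For $\Theta$, we use that $2y\mathrm T_k'(y)-2k\mathrm T_k(y)$ has degree less than $k$.
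\end{proof}

Assume by contradiction that the limit in \eqref{outer} has $\deg p=k$, that is, $\beta\neq0$. Then $b(R_n\rho)/\mu(R_n)\to\beta$ locally uniformly in $\rho$. Choose $L_n\to\infty$ so slowly that
$$|b(L_nR_n)|\geq\tfrac12|\beta|\,\mu(R_n).$$
Since $b$ tends to $0$ at infinity, $|b|$ attains its maximum over $[L_nR_n,\infty)$ at some point $S_n$. We have
\begin{equation}\label{Sn}
\tfrac12|\beta|\,\mu(S_n)\leq\tfrac12|\beta|\,\mu(R_n)\leq|b(S_n)|\leq C\mu(S_n).
\end{equation}

By Section 2.3, a subsequence of $v(S_n\cdot,S_n\cdot)/\mu(S_n)$ converges in $W^{1,\infty}_{\loc}$ to some $V_{\tilde p}$. By \eqref{Sn}, these functions are uniformly bounded on $\Omega_{R_n/S_n}$, and $R_n/S_n\to0$. So $V_{\tilde p}$ is bounded on the whole cone $\{|t|\leq2r\}$. As $V_{t^m}$ is homogeneous of negative degree for $m<k$, it follows that $V_{\tilde p}=\tilde\beta\Theta$. Moreover $\tilde\beta\neq0$, by \eqref{Sn} and Claim \ref{C21}.

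For $|t|\leq r$ we have
$$r^2\big((\pr\Theta)^2-(\pt\Theta)^2\big)+k^2\Theta^2=-k^2\sin^2k\theta+k^2\cos^2k\theta=k^2\cos2k\theta .$$
Since $|\nabla z|\leq C|v||\nabla v|$ near the poles, we obtain, uniformly for $S_n\leq r\leq2S_n$ and $|t|\leq r$,
$$qv=\mu(S_n)^3\big(k^2|\tilde\beta|^2\tilde\beta\cos2k\theta\cos k\theta+o(1)\big),\qquad b(r)=\mu(S_n)\big(\tilde\beta+o(1)\big).$$
Now $\int_0^\pi\cos2k\theta\cos^2k\theta\,d\theta=\pi/4$. Thus \eqref{bprime} gives, almost everywhere on $[S_n,2S_n]$,
$$r\frac d{dr}|b|^2=\mu(S_n)^4\Big(\frac k2|\tilde\beta|^4+o(1)\Big)>0 .$$
This contradicts the choice of $S_n$. Part (ii) of Proposition \ref{P21} is proved.

\subsection{End of the proof of Proposition \ref{P21}}

Write $\mu_n=\mu(R_n)$ and $\lambda_n=\lambda(R_n)$. Apply \eqref{inward} with $R=KR_n$ to the function $v-\mu_nV_p(\cdot/R_n,\cdot/R_n)$. By \eqref{outer}, the first term on the right is $o(R_n^k\mu_n)=o(\lambda_n^k)$. By \eqref{decay}, $\bar f(s)\leq C_K(\lambda_n/s)^{3k}$. At $t=R_n\tau$ and $r=\lambda_n\rho$, this yields
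$$\rho^k\Big|v(R_n\tau,\lambda_n\rho)-\mu_nV_p\big(\tau,\mu_n^{1/k}\rho\big)\Big|\leq o(1)+C_K\rho^{-2k}.$$
By \eqref{Vp}, $\rho^k\mu_nV_p(\tau,\mu_n^{1/k}\rho)\to p(\tau)$. This proves \eqref{match}. \qed

\section{Nonexistence of nonstationary nonradiative solutions}

In this section we obtain a second law for the largest bubble, and we compare it with Proposition \ref{P21}.

\subsection{The virial functional}

Set
$$\delta=\frac{\lambda(R)}R=\mu(R)^{1/k},\qquad u_R(\tau,\rho)=u(R\tau,\lambda(R)\rho),\qquad \chi_\delta(\rho)=\chi(\delta\rho),$$
where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. In this section, double integrals are taken with respect to $\rho\,d\rho\,d\tau$.

\begin{lemma}\label{L31}
For $\phi\in C_c^\infty(\RR)$ and $R$ large,
\begin{equation}\label{vir}
\iint\phi^2\chi_\delta^2|\partial_\tau u_R|^2=2\iint\phi\phi'\chi_\delta^2\;\partial_\tau u_R\cdot\rho\partial_\rho u_R+O(\delta^{2k-2}).
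\end{equation}
Moreover,
\begin{equation}\label{kin}
\iint\phi^2\chi_\delta^2|\partial_\tau u_R|^2\leq
\begin{cases}C_\phi&\text{if }k\geq2,\\ C_\phi(1+|\log\delta|)&\text{if }k=1.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Test the virial identity \eqref{Avir} against $\phi(t/R)^2\chi(r/R)^2$. There is no contribution from $r=0$, by Claim \ref{A1} (v). By \eqref{decay}, the term containing $\chi'$ is $O(R\mu(R)^2)$. Changing variables and dividing by $\lambda(R)^2/R$, we get \eqref{vir}.

On the support of the integrand, \eqref{decay} gives $|\rho\partial_\rho u_R|\leq C\min(1,\rho^{-k})$. So \eqref{kin} follows from \eqref{vir} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Refined control of the largest scale}

\begin{proposition}\label{P31}
In \eqref{outer}, the polynomial $p$ is constant.
\end{proposition}

\begin{proof}
For $k=1$ this is part of Proposition \ref{P21}. Let $k\geq2$. Write $u_n=u_{R_n}$ and $\delta_n=\mu(R_n)^{1/k}$, so that $\delta_n\to0$.

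\medskip

\emph{Step 1. The inner limit.} By \eqref{decay} and \eqref{kin}, $\partial_\rho u_n$ is bounded in $L^\infty_{\loc}(\Pi)$ and $\partial_\tau u_n$ is bounded in $L^2_{\loc}(\Pi)$. Hence a subsequence converges to a map $U$, locally uniformly and weakly in $H^1_{\loc}$.

By \eqref{eq} and the boundedness of $q$, the function $\delta_n^2\partial_\tau^2u_n-\partial_\rho^2u_n$ is bounded in $L^\infty_{\loc}$. Test it against $\psi\,(u_n-U)$, with $\psi\in C_c^\infty(\Pi)$. Since $\delta_n\partial_\tau u_n\to0$ in $L^2_{\loc}$, we find that $\partial_\rho u_n\to\partial_\rho U$ strongly in $L^2_{\loc}$. We can therefore pass to the limit in \eqref{eq}. For almost every $\tau$, $U(\tau,\cdot)$ is a stationary solution, and by \eqref{decay} it has finite energy.

By Claim \ref{A2}, $U(\tau,\cdot)=Q^\iota_{\zeta(\tau)}$. The sign $\iota$ does not depend on $\tau$, because $U$ is continuous and is close to a pole for large $\rho$, locally uniformly in $\tau$. The first component of $Q^\iota_\zeta$ is equivalent to $2\zeta\rho^{-k}$ at infinity. So \eqref{match} gives
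\begin{equation}\label{U}
U(\tau,\cdot)=Q^\iota_{p(\tau)/2}.
\end{equation}

\emph{Step 2. Convexity.} Let $\phi\in C_c^\infty(\RR)$. On the support of $\phi$, the sequence $\chi_{\delta_n}\partial_\tau u_n$ converges weakly to $\partial_\tau U$ in $L^2(\rho\,d\rho\,d\tau)$. Since $k\geq2$, the function $\min(1,\rho^{-k})$ belongs to $L^2(\rho\,d\rho)$. Hence $\chi_{\delta_n}\rho\partial_\rho u_n$ converges strongly to $\rho\partial_\rho U$ in the same space. By \eqref{vir} and weak lower semicontinuity,
\begin{equation}\label{virU}
\iint\phi^2|\partial_\tau U|^2\leq\iint(\phi^2)'\;\partial_\tau U\cdot\rho\partial_\rho U .
\end{equation}

Assume that $\phi$ is supported in an interval where $p\neq0$, and write there $p/2=\ell^ke^{i\alpha}$ with $\ell>0$. By \eqref{U},
$$\partial_\tau U=-\frac{\ell'}\ell\,\rho\partial_\rho U+\alpha'\,(iU^h,0),$$
and the two terms are orthogonal at each point. Moreover $\int|\rho\partial_\rho U|^2\rho\,d\rho=\kappa\ell^2$, for a constant $\kappa\in(0,\infty)$. Thus \eqref{virU} implies
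$$\int\phi^2(\ell')^2\,d\tau\leq-\int(\phi^2)'\ell\ell'\,d\tau=\int\phi^2\big((\ell')^2+\ell\ell''\big)d\tau .$$
Therefore $\ell''\geq0$ wherever $p\neq0$.

If $p$ has degree $m$ with $1\leq m\leq k-1$, then as $\tau\to\infty$,
$$\ell''(\tau)\sim c\,\frac mk\Big(\frac mk-1\Big)\tau^{\frac mk-2},\qquad c>0 .$$
This is negative, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

We may assume that $u$ is not constant. By Propositions \ref{P21} and \ref{P31}, every limit in \eqref{outer} is of the form $p_0r^{-k}$ with $p_0\in\CC$. We have $|p_0|\leq1$ by the definition of $\mu$. Hence, for all large $R$,
$$\sup_{|t|\leq4R}|v(t,2R)|\leq2^{-k+\frac14}\mu(R).$$
Applying this to every $R'\geq R$, we get $\mu(2R)\leq2^{-k+\frac14}\mu(R)$. It follows that $\lambda(R)\leq CR^{1/4}$ for large $R$.

Now take $\phi=1$ on $[-1,1]$ in \eqref{kin}. In the original variables, this gives
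$$\int_{-R}^R\int_0^R|\pt u|^2r\,dr\,dt\leq C\frac{\lambda(R)^2}R\Big(1+\log\frac R{\lambda(R)}\Big)\leq C\frac{\lambda(R)^{3/2}}{R^{1/2}}\leq CR^{-1/8}.$$
Letting $R\to\infty$, we find $\pt u=0$. We conclude by Claim \ref{A2}. \qed

\section{Resolution into solitons}

In this section $u$ is as in Theorem \ref{T1}. We use the notation
$$\partial_\pm=\pt\pm\pr,\qquad A_\pm=r^{1/2}\partial_\pm u .$$
Rays directed by $\partial_+$ are called outgoing, and rays directed by $\partial_-$ are called incoming.

\subsection{Estimates along light rays}

\begin{lemma}\label{L41}
There exist $g,h\in L^2(\RR)$ such that, for all $t\in[0,T_+)$ and almost every $r>0$,
\begin{equation}\label{rays}
|A_-(t,r)|\leq g(t-r)+Cr^{-1/2},\qquad |A_+(t,r)|\leq h(t+r)+Cr^{-1/2}.
\end{equation}
Here $g(s)$ is the limit of $|A_-|$ along the ray $t-r=s$ as $t\to T_+$.

If $T_+<\infty$, there exist finite energy data $(u_0^*,u_1^*)$ such that $\|(u(t)-u_0^*,\pt u(t)-u_1^*)\|_{r>\epsilon}\to0$ as $t\to T_+$, for every $\epsilon>0$.
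\end{lemma}

\begin{proof}
Consider the part of an outgoing ray where the radius is at least $r$. By \eqref{Amod}, \eqref{Aflux} and the Cauchy--Schwarz inequality, the total variation of $|A_-|$ on it is at most $Cr^{-1/2}$. So $g$ is defined almost everywhere (we set $g(s)=0$ for $s\geq T_+$), and the first estimate holds. By Fatou's lemma, $\int g^2\leq CE$. For the second estimate, follow the incoming ray back to time $0$ and take $h=|A_+(0,\cdot)|$.

Let $T_+<\infty$. By \eqref{Atr}, \eqref{Aflux} and \eqref{rays}, the vector $A_\mp$ has a limit at time $T_+$ along almost every ray directed by $\partial_\pm$ which reaches this time at a positive radius. By \eqref{rays} and dominated convergence, $A_\pm(t)$ converge in $L^2_{\loc}(0,\infty)$. By Claim \ref{A1} (iii)--(iv), $u(t)$ converges locally uniformly, and the energy at large radii is small uniformly in $t$. The limit has finite energy by Fatou's lemma.
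\end{proof}

\subsection{Limits of rescaled solutions}

\begin{proposition}\label{P41}
Let $t_n\to T_+$ and $0<\lambda_n\leq\Lambda(t_n)$, with $\Lambda(t_n)/\lambda_n\to\sigma\in[1,\infty]$. Set
$$u_n(\tau,\rho)=u(t_n+\lambda_n\tau,\lambda_n\rho).$$
Along a subsequence, $u_n(0)$ converges locally uniformly on $(0,\infty)$ to some $Q^\iota_\zeta$, and
$$(u_n(0),\partial_\tau u_n(0))\to(Q^\iota_\zeta,0)\quad\text{in }H^1_{\loc}\times L^2_{\loc}$$
on $(0,\infty)$ if $T_+<\infty$, and on $(0,\infty)\setminus\{\sigma\}$ if $T_+=\infty$. If $\sigma<\infty$, then $\zeta=0$.
\end{proposition}

\begin{proof}
Set $J=(-\sigma,\infty)$ if $T_+=\infty$, and $J=(-\infty,\sigma)$ if $T_+<\infty$. By Claim \ref{A1} (iv), a subsequence of $(u_n)$ converges on $J\times(0,\infty)$, locally uniformly and weakly in $H^1_{\loc}$, to a map $\bar u$ of energy at most $E$. We write $A^n_\pm$ and $\bar A_\pm$ for the quantities associated with $u_n$ and $\bar u$.

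\medskip

\emph{Step 1. The limit is a weak solution.} We have
$$\partial_+u_n\cdot\partial_-u_n=\partial_+\big[(u_n-\bar u)\cdot\partial_-u_n\big]-(u_n-\bar u)\cdot\partial_+\partial_-u_n+\partial_+\bar u\cdot\partial_-u_n ,$$
and $\partial_+\partial_-u_n$ is bounded in $L^1_{\loc}$ by the equation. Therefore
\begin{equation}\label{null}
\partial_+u_n\cdot\partial_-u_n\rightharpoonup\partial_+\bar u\cdot\partial_-\bar u
\end{equation}
in the sense of distributions. The left-hand side is bounded in $L^1_{\loc}$, so the convergence also holds in the sense of measures. Since $\partial_+u\cdot\partial_-u=|\pt u|^2-|\pr u|^2$, we can pass to the limit in \eqref{eq}.

\medskip

\emph{Step 2. The limit is stationary.} The estimates \eqref{rays} hold for $u_n$ with the functions
$$g_n(s)=\lambda_n^{1/2}g(t_n+\lambda_ns),\qquad h_n(s)=\lambda_n^{1/2}h(t_n+\lambda_ns).$$
If $T_+<\infty$, then $\lambda_n\to0$, so $g_n$ and $h_n$ tend to $0$ in $L^2_{\loc}(\RR)$. If $T_+=\infty$, they tend to $0$ in $L^2_{\loc}(\RR\setminus\{-\sigma\})$, because $|t_n+\lambda_ns|\to\infty$ locally uniformly on this set. In both cases $\rho|\nabla\bar u|\leq C$ almost everywhere.

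If $\sigma=\infty$, then $J=\RR$ and Theorem \ref{T3} gives $\bar u=Q^\iota_\zeta$.

If $\sigma<\infty$, let $\tau_0=\mp\sigma$ be the finite endpoint of $J$. It corresponds to the time $t=0$ or $t=T_+$. The data of $u_n$ at that time are rescalings of fixed finite energy data, by factors tending to infinity or to zero. Their energy on each compact subset of $(0,\infty)$ thus tends to $0$. By Claim \ref{A1} (iii), the energy of $u_n$ tends to $0$ locally in the region
$$\mathcal Z=\{(\tau,\rho):\ \tau\in J,\ \rho>|\tau-\tau_0|\}.$$
So $\bar u$ is equal to a pole on $\mathcal Z$. Extending $\bar u$ by this constant for $\tau\notin J$, we obtain a weak solution on $\RR$. By Theorem \ref{T3}, it is constant.

\medskip

\emph{Step 3. Strong convergence.} Let $\mathcal O$ be the set $J\times(0,\infty)$, from which we remove the ray $\tau-\rho=-\sigma$ when $T_+=\infty$ and $\sigma<\infty$. Let $\nu_\pm\geq0$ be weak limits of $|A^n_\pm|^2-|\bar A_\pm|^2$ as measures on $J\times(0,\infty)$. By \eqref{Asq} and \eqref{null}, $\partial_\pm\nu_\mp=0$. By Step 2, $\nu_+\leq C/\rho$ on $J\times(0,\infty)$, $\nu_-\leq C/\rho$ on $\mathcal O$, and $\nu_\pm=0$ on $\mathcal Z$ if $\sigma<\infty$.

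Every ray, followed in the direction of increasing $\rho$, either reaches $\rho=\infty$ or enters $\mathcal Z$. Hence $\nu_\pm=0$ on $\mathcal O$, and $\nabla u_n\to\nabla\bar u$ strongly in $L^2_{\loc}(\mathcal O)$.

Finally, let $\psi\geq0$ be a smooth function with compact support in $\{\rho:(0,\rho)\in\mathcal O\}$. By \eqref{Aen}, the functions $\tau\mapsto\int\psi\,e(u_n)\rho\,d\rho$ are uniformly Lipschitz. Near $\tau=0$ they converge in $L^1$ to the constant $\int\psi\,e(Q^\iota_\zeta)\rho\,d\rho$. So they converge to it at $\tau=0$. Together with the weak convergence of $u_n(0)$ to $Q^\iota_\zeta$, this proves the strong convergence at time $0$.
\end{proof}

\subsection{The radiation term}

\begin{lemma}\label{L42}
There is a radiation term as in Theorem \ref{T1} such that, for every $\alpha>0$,
\begin{equation}\label{ext}
\|(u-u_0^*,\pt u-u_1^*)(t)\|_{r>\alpha\Lambda(t)}+\|(u_0^*,u_1^*)(t)\|_{r<\Lambda(t)/2}\to0\quad\text{as }t\to T_+ .
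\end{equation}
Moreover, $E^*=0$ implies $g=0$.
\end{lemma}

\begin{proof}
\emph{The case $T_+<\infty$.} Take the data given by Lemma \ref{L41}. By Proposition \ref{P41} with $\lambda_n=\Lambda(t_n)$, the energy of $u(t)$ in $[\alpha\Lambda(t),2\Lambda(t)]$ tends to $0$. By Claim \ref{A1} (iii), its energy in $[2\Lambda(t),\epsilon]$ is at most the energy of $(u_0^*,u_1^*)$ in $(0,\epsilon+\Lambda(t))$, which is small with $\epsilon$. For $r>\epsilon$ we use Lemma \ref{L41}. This proves \eqref{ext}. The last assertion holds because $g$ is given by the value of $|A_-|$ at time $T_+$.

\medskip

\emph{The case $T_+=\infty$.} By \eqref{Atr},
$$|\partial_+A_-^h|\leq|\partial_+u|\,|v|\,|A_-|+\tfrac12r^{-1/2}|\partial_+u|+k^2r^{-3/2}.$$
By \eqref{Aflux} and \eqref{rays}, the right-hand side is integrable at infinity along almost every outgoing ray $t-r=s$. So $A_-^h$ has a limit there, which we denote by $2\mathcal G(s)$. By Proposition \ref{P41} with $\lambda_n=t_n$, $v$ tends to $0$ along the ray. Since $u\cdot A_-=0$, we get $A_-\to(2\mathcal G(s),0)$. In particular $g=2|\mathcal G|$.

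We claim that
\begin{equation}\label{radf}
\int_{\alpha t}^\infty\Big(|A_--(2\mathcal G(t-r),0)|^2+|A_+|^2+\frac{|v|^2}r\Big)dr\to0 .
\end{equation}
Fix a small $\epsilon>0$. The region $\alpha t\leq r\leq(1-\epsilon)t$ contributes $o(1)$ by Proposition \ref{P41}. The region $r\geq(1+\epsilon)t$ contributes $o(1)$ by Claim \ref{A1} (iii). For fixed $M$, the region $|r-t|\leq M$ contributes $o(1)$ by \eqref{rays} and dominated convergence. By \eqref{rays}, the remaining region contributes at most
$$C\epsilon+C\int_{|s|>M}g^2+C\int_{s>t}h^2 .$$
This proves \eqref{radf}. Let $v_L$ be the free wave associated with $\mathcal G$ by Claim \ref{A3}, and let $\pm\ee$ be the limit of $u$ at $r=\infty$. Then \eqref{ext} follows from \eqref{radf} and Claim \ref{A3}. If $v_L=0$, then $\mathcal G=0$ and so $g=0$.
\end{proof}

In particular, as $t\to T_+$,
\begin{equation}\label{inner}
\int_{\alpha\Lambda(t)}^{\Lambda(t)/2}e\,r\,dr\to0\quad\text{for all }\alpha\in(0,\tfrac12),\qquad \int_0^{\Lambda(t)/2}e\,r\,dr\to E-E^* .
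\end{equation}

\subsection{End of the proof of Theorem \ref{T1}}

\emph{Step 1. Extraction of the bubbles.} Let $t_n\to T_+$. We claim that, along a subsequence, there exist $J\geq0$ and scales $\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\Lambda(t_n)$ with the following two properties.
\begin{itemize}
\item[(a)] For each $j$, $(u,\lambda_{j,n}\pt u)(t_n,\lambda_{j,n}\cdot)\to(Q^{\iota_j}_{\xi_j},0)$ in $H^1_{\loc}\times L^2_{\loc}$, with $\xi_j\neq0$.
\item[(b)] The necks $\mathcal N_{n,L}=(0,\Lambda(t_n)/2]\setminus\bigcup_j[\lambda_{j,n}/L,L\lambda_{j,n}]$ satisfy
$$\lim_{L\to\infty}\limsup_{n\to\infty}\ \sup_{r\in\mathcal N_{n,L}}|v(t_n,r)|=0 .$$
\end{itemize}
Indeed, start with the empty family. Suppose that a family satisfies (a) but not (b). Then, along a subsequence, there are radii $r_n\leq\Lambda(t_n)/2$, asymptotically separated from all the $\lambda_{j,n}$, such that $|v(t_n,r_n)|\geq\eta>0$. Proposition \ref{P41} with $\lambda_n=r_n$ gives a new soliton and shows that $r_n\ll\Lambda(t_n)$. Each soliton carries the energy $2k$, so the process stops.

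By (b), $u(t_n)$ stays near a single pole on each component of $\mathcal N_{n,L}$. Hence the signs $\iota_j$ alternate.

\medskip

\emph{Step 2. The number of bubbles is constant.} For $a\in(0,1)$, let $N_a(t)$ be the largest $J$ for which there exist $r_0<\dots<r_J\leq\Lambda(t)/2$ such that the numbers $z(t,r_i)$ have alternating signs and modulus at least $a$. Along a subsequence as in Step 1, $N_a(t_n)=J$ for large $n$. Therefore $N_{1/4}(t)=N_{3/4}(t)$ for all $t$ close to $T_+$.

The map $t\mapsto u(t)$ is continuous in $L^\infty$ by Claim \ref{A1} (iv). So for $t'$ close to $t$ we have $N_{3/4}(t')\leq N_{1/4}(t)$ and $N_{3/4}(t)\leq N_{1/4}(t')$. The common value is thus locally constant, and equal to a fixed integer $N$ near $T_+$. In Step 1 we always have $J=N$. The signs $\iota_j$ are also fixed, since $\iota_N$ is the sign of $z(t,\Lambda(t)/2)$.

For $t$ close to $T_+$, choose a zero $r_j(t)$ of $z(t,\cdot)$ in the $j$-th passage between the levels $\pm\frac12$, and set $\zeta_j(t)=r_j(t)^kv(t,r_j(t))$. Along any subsequence as in Step 1,
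\begin{equation}\label{zeta}
\frac{\zeta_j(t_n)}{\lambda_{j,n}^k\,\xi_j}\to1 .
\end{equation}
By continuity in $L^\infty$, each $t$ has a neighbourhood on which $\zeta_j(t')/\zeta_j(t)=1+o(1)$, where $o(1)\to0$ as $t\to T_+$. Using a partition of unity in time, we may therefore assume that $\zeta_j$ is continuous, without affecting \eqref{zeta}.

\medskip

\emph{Step 3. The necks carry no energy.} Set $D=E-E^*-2kN$. By (a) and \eqref{inner}, along any subsequence as in Step 1,
\begin{equation}\label{neck}
\lim_{L\to\infty}\lim_{n\to\infty}\int_{\mathcal N_{n,L}}e(t_n)\,r\,dr=D .
\end{equation}
Adding \eqref{Amul} and twice \eqref{Avir}, we obtain
\begin{equation}\label{comb}
\pt X=\pr Y-r\omega,\qquad X=r\,v\cdot\pt v+2r^2\pt u\cdot\pr u,
\end{equation}
where $|X|+|Y|\leq Cr^2e$ and
$$\omega=2|\pt u|^2-|\pt v|^2+|\pr v|^2+\frac{k^2-q}{r^2}|v|^2,\qquad |\omega|\leq Ce .$$
Where $|v|$ is small, $\omega=2e\,(1+O(|v|^2))$. For a soliton, $\int_0^\infty\omega\,r\,dr=0$ by \eqref{comb}. So (a), (b) and \eqref{neck} give
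\begin{equation}\label{Klim}
\int_0^{\Lambda(t)/2}\omega(t)\,r\,dr\to2D\quad\text{as }t\to T_+,
\end{equation}
because every sequence of times has a subsequence along which this holds.

Let $I_S$ be the time interval on which $S\leq\Lambda(t)\leq2S$. It has length $S$. We let $S\to\infty$ if $T_+=\infty$, and $S\to0$ if $T_+<\infty$. Multiply \eqref{comb} by $\chi(4r/S)$, where $\chi$ is the cut-off function of Section 3.1, and integrate over $I_S\times(0,\infty)$. There is no contribution from $r=0$, by Claim \ref{A1} (v).

By \eqref{inner}, the term containing $Y$ is $o(S)$. The boundary terms in time are bounded by $C\int_0^{S/2}r\,e\,r\,dr$. For every $\alpha>0$ this is at most $C\alpha SE+o(S)$, again by \eqref{inner}, so it is $o(S)$. By \eqref{Klim} and \eqref{inner}, the term containing $\omega$ is $2DS+o(S)$. We conclude that $D=0$.

\medskip

\emph{Step 4. Conclusion.} It suffices to prove \eqref{res} along a subsequence as in Step 1. On $r>\Lambda(t_n)/2$, it follows from \eqref{ext}, since the solitons have vanishing energy there. On each interval $[\lambda_{j,n}/L,L\lambda_{j,n}]$, it follows from (a), \eqref{zeta} and \eqref{ext}. On $\mathcal N_{n,L}$, every term in \eqref{res} has a norm which tends to $0$ as $n\to\infty$ and then $L\to\infty$. For $u$ itself, this is \eqref{neck} with $D=0$.

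The separation of the scales follows from \eqref{zeta}, and $D=0$ is the energy identity. \qed

\section{Nonexistence of elastic collisions and size of the defect}

\begin{proposition}\label{P51}
A solution on $(T_-,T_+)$ which is pure at both $T_-$ and $T_+$ is stationary.
\end{proposition}

\begin{proof}
The first estimate in \eqref{rays} is obtained by following rays forward in time, so it holds on all of $(T_-,T_+)$. By Lemma \ref{L42}, purity at $T_+$ gives $g=0$. Hence $|A_-|\leq Cr^{-1/2}$. By time reversal, purity at $T_-$ gives $|A_+|\leq Cr^{-1/2}$. Thus $r|\nabla u|$ is bounded.

If $T_+$ is finite, then $(u,\pt u)$ converges at $T_+$ to $(\pm\ee,0)$, locally in $H^1\times L^2$ on $r>0$. We extend $u$ by this constant for $t\geq T_+$, and proceed likewise if $T_-$ is finite. The result is a weak solution on $\RR$, to which Theorem \ref{T3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
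By Proposition \ref{P51}, $E^*>0$. The energy identity of Theorem \ref{T1} at the two ends gives $2kN_-=E=2kN_++E^*$. Hence $N_+\leq N_--1$ and $E^*=2k(N_--N_+)$.

Assume now that $T_+=\infty$. The product $z(t,0^+)\,z(t,\infty)\in\{\pm1\}$ does not depend on $t$, by continuity in $L^\infty$. At both ends of the time interval, the radiation is either trivial or a free wave. So \eqref{ext} and Claim \ref{A3} show that $\int_{\Lambda/2}^\infty|v|^2\,dr/r\to0$, and hence $v\to0$ uniformly on $r\geq\Lambda/2$. By Steps 1 and 2 of Section 4.4, the product above equals both $(-1)^{N_-}$ and $(-1)^{N_+}$. Therefore $N_--N_+$ is even, and $N_+\leq N_--2$.
\end{proof}

\appendix

\section{Preliminary results on the equation}

\subsection{Identities for weak solutions}

Recall that $\partial_\pm=\pt\pm\pr$ and $A_\pm=r^{1/2}\partial_\pm u$. Set $\Gamma=k^2\big((v,0)-|v|^2u\big)$, so that $|\Gamma|\leq k^2|v|$.

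\begin{claim}\label{A1}
Let $u$ be a weak solution with energy at most $E$.
\begin{enumerate}
\item[\rm (i)] Transport. The function $A_\mp$ is locally absolutely continuous along almost every ray directed by $\partial_\pm$, and
\begin{gather}
\partial_\pm A_\mp=-(\partial_\pm u\cdot A_\mp)\,u\pm\tfrac12r^{-1/2}\partial_\pm u-r^{-3/2}\Gamma,\label{Atr}\\
\big|\partial_\pm|A_\mp|\big|\leq\tfrac12r^{-1/2}|\partial_\pm u|+k^2r^{-3/2},\label{Amod}\\
\partial_\pm|A_\mp|^2=\pm\,\partial_+u\cdot\partial_-u-\frac{k^2}r\,\partial_\mp|v|^2 .\label{Asq}
\end{gather}
\item[\rm (ii)] Balance laws. In the sense of distributions in $r>0$,
\begin{gather}
\pt(re)=\pr(r\,\pt u\cdot\pr u),\label{Aen}\\
\pt(r^2\pt u\cdot\pr u)=\tfrac12\pr\big(r^2|\pt u|^2+r^2|\pr u|^2-k^2|v|^2\big)-r|\pt u|^2,\label{Avir}\\
\pt(r\,v\cdot\pt v)=\pr(r\,v\cdot\pr v)+r\big(|\pt v|^2-|\pr v|^2\big)-\frac{k^2-q}r|v|^2 .\label{Amul}
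\end{gather}
\item[\rm (iii)] Finite speed and flux. Assume that $u$ is a solution or is locally Lipschitz. If $|t-t'|<a<b\leq\infty$, the energy at time $t$ in $(a,b)$ is at most the energy at time $t'$ in $(a-|t-t'|,b+|t-t'|)$. Along almost every ray directed by $\partial_\pm$,
\begin{equation}\label{Aflux}
\int\Big(r|\partial_\pm u|^2+\frac{|v|^2}r\Big)dr\leq CE .
\end{equation}
\item[\rm (iv)] Pointwise bounds. We have $|v(t,r)|^2\leq\frac2k\int_r^\infty e(t)\,r'dr'$. On compact subsets of $\{r>0\}$, $u$ is H\"older continuous in $(t,r)$, with bounds depending only on $E$. If $u$ is a solution, $t\mapsto u(t)$ is continuous in $L^\infty(0,\infty)$.
\item[\rm (v)] The axis. The identities \eqref{Avir} and \eqref{Amul} may be tested against smooth functions with bounded support which do not vanish at $r=0$.
\end{enumerate}
\end{claim}

\begin{proof}
Equation \eqref{eq} reads
$$\partial_+\partial_-u=\frac1r\pr u-(\partial_+u\cdot\partial_-u)u-\frac\Gamma{r^2},$$
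which is \eqref{Atr}. The right-hand side is locally integrable, and this gives the absolute continuity. Take the scalar product of \eqref{Atr} with $A_\mp$ along almost every ray, and use $u\cdot A_\mp=0$. This proves \eqref{Amod} and \eqref{Asq}.

The sum of the two identities \eqref{Asq} is \eqref{Aen}. Their difference, multiplied by $r$, gives \eqref{Avir}. Identity \eqref{Amul} follows by multiplying the equation for $v$ by $rv$.

In (iii), $\nabla u$ is continuous in time with values in $L^2_{\loc}$; in the Lipschitz case this follows from \eqref{Atr}. We integrate \eqref{Aen} over regions bounded by rays and use
$$e\pm\pt u\cdot\pr u=\tfrac12|\partial_\pm u|^2+\frac{k^2|v|^2}{2r^2}.$$

The first bound in (iv) follows from $|v(r)|^2\leq2\int_r^\infty|v||\pr v|$. The H\"older bound follows by interpolation, since $u$ is locally bounded in $H^1$ and Lipschitz in time with values in $L^2_{\loc}$. For a solution, the same inequality applied to differences shows that $v$ is continuous in $L^\infty$. Near $r=0$ and $r=\infty$, $|v|$ is then small locally uniformly in time, and $z=\pm(1-|v|^2)^{1/2}$ with a fixed sign. So $z$ is also continuous in $L^\infty$.

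For (v), insert a cut-off at $r\sim\epsilon$. The error is bounded by the time integral of the energy in $(0,2\epsilon)$, which tends to $0$ with $\epsilon$.
\end{proof}

\subsection{Stationary solutions and free waves}

\begin{claim}\label{A2}
The stationary weak solutions of \eqref{eq} are the maps \eqref{Q}.
\end{claim}

\begin{proof}
In the variable $s=\log r$, a stationary solution solves an autonomous ordinary differential equation and is smooth. The quantities $|\partial_su|^2-k^2|v|^2$ and $\operatorname{Im}(\bar v\,\partial_sv)$ are constant. Both vanish, since the energy is finite. If $v$ vanishes at one point, then so does $\partial_su$, and $u$ is a pole. Otherwise $v$ has constant argument $\alpha$, and $u=(e^{i\alpha}\sin\psi,\cos\psi)$ with $\partial_s\psi=\pm k\sin\psi$. Integrating this equation gives \eqref{Q}.
\end{proof}

\begin{claim}\label{A3}
For every $\mathcal G\in L^2(\RR;\CC)$ there is a unique finite energy solution $v_L$ of \eqref{free} such that, as $t\to+\infty$,
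$$\int_0^\infty\Big(|r^{1/2}\pt v_L-\mathcal G(t-r)|^2+|r^{1/2}\pr v_L+\mathcal G(t-r)|^2+\frac{|v_L|^2}r\Big)dr\to0 .$$
\end{claim}

The function $r^{-k}v_L$ is a radial free wave in space dimension $2k+2$. Claim \ref{A3} is therefore the radial case of Friedlander's theorem on radiation fields \cite{Fr}, in the form given in \cite[Theorem 2.1]{DKM2}, applied to the real and imaginary parts.

\end{document}
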